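\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vis}{\mathrm{vis}}
\newcommand{\hid}{\mathrm{hid}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Conjugate variables are not gradients]{Free descent, conjugate variables and entropic consequences: a counterexample to the cyclic-gradient conjecture}
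\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Voiculescu's cyclic-gradient conjecture. For every $m\geq2$, we construct a bounded self-adjoint $m$-tuple whose conjugate variables exist and are bounded, but are not an $L^2$-limit of cyclic gradients. The tuple is a free semicircular perturbation and generates an $R^\omega$--embeddable algebra. The conjecture therefore holds only for a single variable.

The proof exhibits a smooth periodic curve of tuples, all with the same law, whose velocity is not orthogonal to the conjugate variables. The main estimate is a descent along the sliced free gradient, reminiscent of the free Bochner method of Diez (2026).

As consequences, the free entropy defined through cyclic gradients differs from Voiculescu's $\chi^*$, no function of the law has the conjugate variables as its gradient along smooth curves, and stationarity under an $L^2$ gradient drift does not imply the Schwinger--Dyson equation.
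\end{abstract}

\maketitle

\section{Introduction}

\subsection{The classical score and its free counterpart}

Let $\mu=\varrho\,dx$ be a probability measure on $\R^m$ with finite Fisher information. Its score $\xi=-\nabla\varrho/\varrho$ is characterized by
\[
\int \xi\cdot F\,d\mu=\int\operatorname{div}F\,d\mu,
\qquad F\in C_c^\infty(\R^m;\R^m).
\]
The score belongs to the $L^2(\mu)$-closure of the gradients of test functions. It is thus orthogonal to every velocity field which leaves $\mu$ unchanged to first order. This fact makes the score a tangent vector to the space of measures, where it represents the gradient of the entropy (see~\cite[Chapter~10]{AGS}).

\par\vspace{0.5em}
Voiculescu~\cite{Voic} defined the \emph{conjugate variables} $\xi=(\xi_1,\ldots,\xi_m)$ of a non-commutative tuple $X$ by the analogous formula, with free difference quotients in place of partial derivatives. The role of gradients is played by the \emph{cyclic gradients} $\mathscr DP(X)$ of polynomials. Their orthogonal complement consists of the vector fields which preserve the trace to first order~\cite{Cyclo}. There is, however, no density whose logarithm could serve as a potential for $\xi$. Voiculescu's \emph{cyclic-gradient conjecture} asserts that $\xi$ is nevertheless an $L^2$-limit of cyclic gradients whenever it exists. The question is recorded in the problem list of the 2006 AIM workshop on free analysis~\cite[Section~0.2, Q.4]{Aim} and is discussed by Mai and Speicher~\cite[Remark~1.2]{MS}. It also arises in the large deviation bounds of Cabanal-Duvillard and Guionnet~\cite{CDG1,CDG2}, which only test the conjugate variables against cyclic gradients.

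\par\vspace{0.5em}
Several results supported the conjecture. It is immediate for one variable, and it holds by definition for free Gibbs laws. Miyagawa and Speicher~\cite{MiSp} constructed a potential for finite $q$--Gaussian families, for all $-1<q<1$. Sufficiently regular conjugate variables have a symmetric Jacobian, as shown by Dabrowski~\cite{Dab14}, and for polynomial vector fields this symmetry characterizes cyclic gradients~\cite{MS}.

\par\vspace{0.5em}
We prove that the conjecture fails for every $m\geq2$ (Theorem~\ref{main}). The counterexamples have the form $X=Z+S$, where $S$ is a standard semicircular family free from $Z$. These are the tuples used to define the non-microstates free entropy $\chi^*$, and their conjugate variables have operator norm at most $2$.

\subsection{Descent along the free gradient and a loop of constant law}

Our main estimate resembles the descent argument by which Diez~\cite{Diez} proved that positively curved free Laplacians have compact resolvent. There, a commutation formula and a curvature bound show that a projection of the free gradient lowers the spectral level by a fixed amount. One then iterates until only the constants remain. The free KLS bound of the same paper combines the \emph{sliced} gradient $(\id\otimes\tau)\partial_i$ with co-associativity. The cyclic-gradient conjecture appears in~\cite{Diez} only as background.

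We run a descent with the sliced gradient. Our tuple $X=Y+\sqrt tS$ satisfies no curvature assumption, but the noise $S$ has curvature exactly one, and this is enough to make each step a contraction (Theorem~\ref{descent}). Iterating, we bound the conditional expectation of any $a\in W^*(Y)$ onto $W^*(X)$ by an $\ell^2$-norm of free cumulants (Corollary~\ref{cumulant}). This is a free version of the bound of Schramm and Wein~\cite{SW} for low-degree polynomial estimators, and we claim no novelty for the principle. What matters here is that the bound is uniform in the degree, so it controls the whole von Neumann algebra.

\par\vspace{0.5em}
To contradict the conjecture, it suffices to find a velocity $V$ which preserves the law of $Y$ and satisfies
\[
\sum_i\ip{V_i}{E_{W^*(X)}Y_i}_2\neq0.
\]
Without the conditional expectation, this sum vanishes. We take for $Y$ a free Poisson family indexed by a circle, and for $V$ the velocity given by rotating the circle. Each point of the circle carries $n$ free symmetries with a small amplitude, of order $\rho$. The amplitude doubles along a short arc and returns to its initial value along the complementary arc. One additional variable marks the short arc.

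Thanks to this mark, the part of $V$ carried by the short arc can be recovered from $X$, and it contributes an amount of order $n\rho^2$ to the sum. The part carried by the long arc should cancel this contribution. However, the descent estimate shows that it is almost orthogonal to $W^*(X)$ as soon as $2\sqrt n\rho^2\leq1$. The factor $\sqrt n$ comes from Kesten's bound~\cite{Kesten} for the regular tree, and it allows $n\rho^2$ to be as large as we wish. A matrix amplification finally reduces the number of variables to two.

The design of the loop is guided by two known phenomena, although no result about them is used. The first is the appearance of outliers in spiked random matrices~\cite{BBP}. The second is the hysteresis which accompanies hard phases in statistical inference (see~\cite{ZK}).

\subsection{Consequences and applications}

Replacing $\xi$ by its projection onto the cyclic gradients in the definition of $\chi^*$ gives an entropy $\chi^{\cyc}$ of the type considered in~\cite{CDG1,CDG2}. By the theorem of Biane, Capitaine and Guionnet~\cite{BCG}, the microstates free entropy satisfies
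\[
\chi\leq\chi^*\leq\chi^{\cyc}.
\]
OpenAI~\cite{OAI} recently showed that the first inequality can be strict; see also Jekel~\cite{Jekel}. We show that the second one can be strict as well, already for two variables. We also deduce that no function of the law has $\xi$ as its gradient along smooth curves, and that the free analogue of a theorem of Bogachev and R\"ockner~\cite{BR} on invariant measures is false.

We do not know whether our examples have Lipschitz conjugate variables in the sense of~\cite{Dab14}. The conjecture restricted to that class is not decided here.

\section{Preliminaries}

\subsection{Conjugate variables and cyclic gradients}

All von Neumann algebras carry a faithful normal tracial state $\tau$. Free products are taken with respect to these traces, and $E_N$ is the trace-preserving conditional expectation onto a subalgebra $N$. We write $\ip{x}{y}_2=\tau(y^*x)$ and $\norm{x}_1=\tau(\abs{x})$, and $\norm{x}$ is the operator norm. For tuples, inner products and squared $L^2$-norms are summed over the coordinates.

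Let $\mathscr P=\C\langle x_1,\ldots,x_m\rangle$. The free difference quotients and the cyclic derivatives are given on a monomial $P$ by
\[
\partial_iP=\sum_{P=P_1x_iP_2}P_1\otimes P_2,
\qquad
\mathscr D_iP=\sum_{P=P_1x_iP_2}P_2P_1.
\]

\begin{definition}[Voiculescu~\cite{Voic}]
Let $X$ be a bounded self-adjoint $m$-tuple and let $N=W^*(X)$. We say that $\xi\in L^2(N)^m$ is the tuple of \emph{conjugate variables} of $X$ if
\begin{equation}\label{SD}
\tau(\xi_iP(X))=(\tau\otimes\tau)(\partial_iP(X)),
\qquad P\in\mathscr P,\quad 1\leq i\leq m.
\end{equation}
The \emph{free Fisher information} is then $\Phi^*(X)=\norm{\xi}_2^2$. We denote by $\cG(X)$ the closure of $\{\mathscr DP(X):P\in\mathscr P\}$ in $L^2(N)^m$.
\end{definition}

\begin{conjecture}[Voiculescu, see~\cite{Aim,MS}]\label{conj}
If $X$ has conjugate variables $\xi$, then $\xi\in\cG(X)$.
\end{conjecture}

Let $S=(S_1,\ldots,S_m)$ be a standard semicircular family free from a von Neumann algebra $\cY$. On the algebraic free product $\cY\langle S\rangle$, let $\nabla_i$ be the derivation into $\cY\langle S\rangle\otimes\cY\langle S\rangle$ which vanishes on $\cY$ and satisfies $\nabla_iS_j=\delta_{ij}\,1\otimes1$.

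\begin{proposition}[{Voiculescu~\cite[Section~3]{Voic}}]\label{noise}
For every $g\in\cY\langle S\rangle$,
\begin{equation}\label{ibp}
\tau(gS_i)=(\tau\otimes\tau)(\nabla_ig).
\end{equation}
If $Y\in\cY^m$ is self-adjoint, $t>0$, $X=Y+\sqrt tS$ and $N=W^*(X)$, then $X$ has conjugate variables
\begin{equation}\label{xi}
\xi_i=t^{-1/2}E_N(S_i)=t^{-1}\bigl(X_i-E_N(Y_i)\bigr).
\end{equation}
\end{proposition}

Our obstruction to Conjecture~\ref{conj} is the following.

\begin{lemma}\label{criterion}
In the setting of Proposition~\ref{noise}, let $(\alpha_r)_{r\in\R}$ be a group of trace-preserving automorphisms of $\cY$. Suppose that $V=\frac{d}{dr}\big|_{r=0}\alpha_r(Y)$ exists in operator norm. Then $V$ is orthogonal to $\cG(X)$, and
\begin{equation}\label{work}
t\ip{V}{\xi}_2=-\sum_i\ip{V_i}{E_NY_i}_2.
\end{equation}
In particular, $\xi\notin\cG(X)$ if $\ip{V}{\xi}_2\neq0$.
\end{lemma}

\begin{proof}
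The law of $\alpha_r(Y)+\sqrt tS$ does not depend on $r$. Differentiating the trace of a polynomial $P$ at $r=0$ gives $\sum_i\tau(V_i\mathscr D_iP(X))=0$. As $V$ is self-adjoint, this is the stated orthogonality. The choice $P=\frac12\sum_ix_i^2$ gives $\ip{V}{X}_2=0$, and~\eqref{work} follows from~\eqref{xi}.
\end{proof}

\subsection{Free products and free Poisson families}

We denote the free cumulants by $\kappa_k$, and we will need three standard facts.

\begin{lemma}\label{freeexp}
Let $M_1$ and $M_2$ be free von Neumann subalgebras, and let $Q\subset M_1$ be a von Neumann subalgebra. Then $E_{Q\vee M_2}(a)=E_Q(a)$ for every $a\in M_1$.
\end{lemma}

\begin{proof}
The algebra generated by $Q$ and $M_2$ is spanned by $Q$ and by the alternating centered words which contain a letter from $M_2$. By freeness, these words are orthogonal to $M_1$. Hence $a-E_Q(a)$ is orthogonal to $Q\vee M_2$.
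\end{proof}

\begin{proposition}[{Nica--Speicher~\cite[Lecture~12]{NS}}]\label{poisson}
Let $s$ be a standard semicircular variable free from $\cA$, and put $\pi(a)=sas$ for $a\in\cA$. Then
\[
\kappa_k\bigl(\pi(a_1),\ldots,\pi(a_k)\bigr)=\tau(a_1\cdots a_k),
\qquad k\geq1.
\]
\end{proposition}

The map $\pi$ is linear and positive. Since $\norm s=2$, we obtain from the cases $k=1,2$ that
\begin{equation}\label{pi}
\norm{\pi(a)}\leq4\norm a,\qquad
\tau(\pi(a))=\tau(a),\qquad
\tau(\pi(a)\pi(a'))=\tau(aa')+\tau(a)\tau(a').
\end{equation}
If $p$ is a central projection of $\cA$, the sets $\pi(p\cA)$ and $\pi((1-p)\cA)$ are free, because their mixed cumulants vanish.

\begin{proposition}[{Voiculescu's matrix model, see~\cite[Chapter~9]{MiS}}]\label{matrix}
Let $(c_{ij})$ be a self-adjoint $d\times d$ matrix whose diagonal entries are standard semicircular and whose entries above the diagonal are standard circular. Suppose that these entries and $\cY$ are $*$--free. Then $\Sigma=d^{-1/2}(c_{ij})$ is a standard semicircular variable, free from $M_d(\cY)$ for the normalized trace $\mathrm{tr}_d\otimes\tau$.
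\end{proposition}

Indeed, $\Sigma$ is an $M_d(\cY)$-valued semicircular variable whose covariance is $a\mapsto(\mathrm{tr}_d\otimes\tau)(a)1$.

\section{Semicircular noise and descent}

\subsection{The sliced Bochner estimate}

In this section, $Y\in\cY^m$ is any self-adjoint tuple, $t>0$, $X=Y+\sqrt tS$ and $N=W^*(X)$. Define the lowering maps $d_i:\mathscr P\to\mathscr P$ on monomials by
\[
d_iP=\sum_{P=P_1x_iP_2}\tau(P_2(X))\,P_1.
\]
Thus $d_iP$ is obtained by projecting the second leg of $\partial_iP$ onto the constants. For a word $w=w_1\cdots w_k$ in the letters $1,\ldots,m$, we put $\abs w=k$ and $d_w=d_{w_1}\cdots d_{w_k}$. The empty word is allowed.

\begin{theorem}\label{descent}
For every $P\in\mathscr P$,
\begin{equation}\label{onestep}
\abs{\tau(P(X))}^2+t\sum_{i=1}^m\norm{(d_iP)(X)}_2^2\leq\norm{P(X)}_2^2.
\end{equation}
Consequently,
\begin{equation}\label{allsteps}
\sum_wt^{\abs w}\,\bigl|\tau\bigl((d_wP)(X)\bigr)\bigr|^2\leq\norm{P(X)}_2^2.
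\end{equation}
\end{theorem}

\begin{proof}
For $g\in\cY\langle S\rangle$, set
\[
\ell_ig=(\id\otimes\tau)\nabla_ig,
\qquad
R_ig=gS_i-\ell_ig.
\]
If $\nabla_ig=\sum g'\otimes g''$, then $\nabla_i(g^*)=\sum(g'')^*\otimes(g')^*$. Hence~\eqref{ibp} and the Leibniz rule give
\[
\tau(g^*fS_i)=\tau((\ell_ig)^*f)+\tau(g^*\ell_if),
\]
which means that
\begin{equation}\label{adjoint}
\ip{R_if}{g}_2=\ip{f}{\ell_ig}_2.
\end{equation}
Next, we apply~\eqref{ibp} in the second tensor leg and use the co-associativity relation $(\id\otimes\nabla_j)\nabla_i=(\nabla_i\otimes\id)\nabla_j$. This yields
\[
\ell_i(fS_j)
=\delta_{ij}f+(\id\otimes\tau\otimes\tau)(\id\otimes\nabla_j)\nabla_if
=\delta_{ij}f+\ell_i\ell_jf.
\]
We have obtained the commutation formula
\begin{equation}\label{comm}
\ell_iR_j=\delta_{ij}\,\id.
\end{equation}
By~\eqref{adjoint} and~\eqref{comm}, the maps $R_i$ are $L^2$-isometries whose ranges are orthogonal to each other and to $1$. The element $h=\tau(g)1+\sum_iR_i\ell_ig$ therefore satisfies
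\[
\norm h_2^2=\abs{\tau(g)}^2+\sum_i\norm{\ell_ig}_2^2=\ip{h}{g}_2,
\]
so that $\norm h_2\leq\norm g_2$. For $g=P(X)$ we have $\ell_ig=\sqrt t\,(d_iP)(X)$, and~\eqref{onestep} follows.

We now apply~\eqref{onestep} to each $d_iP$ and continue. Induction on $k$ gives
\[
\sum_{\abs w<k}t^{\abs w}\bigl|\tau\bigl((d_wP)(X)\bigr)\bigr|^2
+t^k\sum_{\abs w=k}\norm{(d_wP)(X)}_2^2\leq\norm{P(X)}_2^2.
\]
Each step lowers the degree, so the choice $k>\deg P$ proves~\eqref{allsteps}.
\end{proof}

\begin{remark}
Formula~\eqref{comm} is the usual relation between free annihilation and creation operators. Its right-hand side is the Jacobian of the conjugate variables of $S$, that is, the curvature of the noise in the sense of~\cite{Diez}. For general conjugate variables, the corresponding identity is due to Mai (see~\cite[Section~3]{AJW}).
\end{remark}

\subsection{A bound for the conditional expectation}

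The next statement is the free form of the cumulant bound of Schramm and Wein~\cite{SW}.

\begin{corollary}\label{cumulant}
For every $a\in\cY$,
\[
\norm{E_Na}_2^2\leq\sum_{k\geq0}t^{-k}\sum_{\abs w=k}
\bigl|\kappa_{k+1}(a,Y_{w_1},\ldots,Y_{w_k})\bigr|^2.
\]
\end{corollary}

\begin{proof}
Let $P$ be a monomial. By the definition of $d_w$, the number $\tau((d_wP)(X))$ is a sum over the occurrences of $w$ as a subsequence of $P$. Each occurrence contributes the product of the traces of the $\abs w+1$ gaps that it leaves. Now expand $\tau(aP(X))$ by the moment--cumulant formula, and group the non-crossing partitions according to the block containing $a$. We get
\[
\tau(aP(X))=\sum_{k\geq0}\sum_{\abs w=k}
\kappa_{k+1}(a,X_{w_1},\ldots,X_{w_k})\,\tau\bigl((d_wP)(X)\bigr).
\]
This extends by linearity to all $P\in\mathscr P$. As $S$ is free from $\cY$ and $a\in\cY$, we may replace $X$ by $Y$ in these cumulants. We conclude by the Cauchy--Schwarz inequality and~\eqref{allsteps}, taking the supremum over $\norm{P(X)}_2\leq1$.
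\end{proof}

\section{Conjugate variables which are not gradients}

\subsection{Construction of the loop}

We fix the following constants, without trying to optimize them:
\begin{equation}\label{constants}
n=4\cdot10^{36},\qquad
\rho=(2\sqrt n)^{-1/2},\qquad
L=10^8,\qquad
\varepsilon=10^{-8}\rho^2.
\end{equation}
Then $2\sqrt n\rho^2=1$, whereas $n\rho^2=10^{18}$.

Let $G$ be the free product of $n$ copies of $\mathbb Z/2\mathbb Z$, and let $u_1,\ldots,u_n\in L(G)$ be its canonical generators. They are self-adjoint unitaries of trace zero. The trace of a word in the $u_i$ is $0$ or $1$. Moreover, $\sum_iu_i$ is the adjacency operator of the $n$-regular tree, whose norm is $2\sqrt{n-1}$ by Kesten~\cite{Kesten}. Therefore
\begin{equation}\label{kesten}
\sum_{\abs w=k}\abs{\tau(u_{w_1}\cdots u_{w_k})}^2
=\tau\Bigl(\Bigl(\sum_{i=1}^nu_i\Bigr)^k\Bigr)\leq(2\sqrt n)^k.
\end{equation}

Let $\mathbb T=\R/\mathbb Z$ with Lebesgue measure. Choose a smooth function $b:\mathbb T\to[0,1]$, supported in $(0,\varepsilon)$, which increases from $0$ to $1$, then decreases to $0$, and satisfies $\int b^2\geq\varepsilon/2$. Then
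\begin{equation}\label{gamma}
\int\abs{b'}=2,
\qquad
\gamma:=\frac{\log2}{\int b^2}\leq\frac2\varepsilon.
\end{equation}
Define the amplitude on $[0,\varepsilon]$ by
\[
\sigma(\theta)=\frac\rho2\exp\Bigl(\gamma\int_0^\theta b^2\Bigr).
\]
It equals $\rho/2$ near $0$ and $\rho$ near $\varepsilon$. We extend it to a smooth function $\sigma:\mathbb T\to[\rho/2,\rho]$.

Put $\cA=L^\infty(\mathbb T)\bar\otimes L(G)$ and $\cY=\cA*W^*(s)$, and let $\pi(a)=sas$ as in Proposition~\ref{poisson}. Functions on $\mathbb T$ are regarded as central elements of $\cA$. Our tuple has $n+1$ coordinates:
\[
Y_0=L\,\pi(b),
\qquad
Y_i=\pi(\sigma u_i),\quad1\leq i\leq n.
\]
The rotations $f\mapsto f(\cdot+r)$ extend to trace-preserving automorphisms $\alpha_r$ of $\cY$ which fix $L(G)$ and $s$. The curve $r\mapsto\alpha_r(Y)$ is periodic and smooth in operator norm. Its velocity at $r=0$ is
\[
V_0=L\,\pi(b'),
\qquad
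V_i=\pi(\sigma'u_i),\quad1\leq i\leq n.
\]

\subsection{Pairing the velocity with the conjugate variables}

\begin{theorem}\label{many}
Let $S=(S_0,\ldots,S_n)$ be a standard semicircular family free from $\cY$, and let $1\leq t\leq2$. The conjugate variables $\xi$ of $X=Y+\sqrt tS$ satisfy $\ip{V}{\xi}_2<0$. In particular, $\xi\notin\cG(X)$.
\end{theorem}

\begin{proof}
Let $N=W^*(X)$. By Lemma~\ref{criterion}, we must show that
\begin{equation}\label{goal}
\sum_{i=0}^n\ip{V_i}{E_NY_i}_2>0.
\end{equation}
Let $p\in\cA$ be the indicator of $[0,\varepsilon]$. We call this arc \emph{visible} and its complement \emph{hidden}. For $1\leq i\leq n$, we split $Y_i$ and $V_i$ accordingly:
\begin{align*}
Y_i^{\vis}&=\pi(p\sigma u_i),&Y_i^{\hid}&=\pi((1-p)\sigma u_i),\\
V_i^{\vis}&=\pi(p\sigma'u_i),&V_i^{\hid}&=\pi((1-p)\sigma'u_i).
\end{align*}
By Proposition~\ref{poisson}, the algebras
\[
M_1=W^*\bigl(\pi((1-p)\cA),S_1,\ldots,S_n\bigr),
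\qquad
M_2=W^*\bigl(\pi(p\cA),S_0\bigr)
\]
are free. Setting $W_i=Y_i^{\hid}+\sqrt tS_i$, we have
\begin{equation}\label{split}
X_0\in M_2,\qquad X_i=W_i+Y_i^{\vis},\qquad W_i\in M_1,\qquad Y_i^{\vis}\in M_2.
\end{equation}
We also note from~\eqref{pi} that, for $1\leq i\leq n$,
\begin{equation}\label{sizes}
\norm{Y_i},\ \norm{Y_i^{\vis}}\leq4\rho,\qquad
\norm{Y_i}_2\leq\rho,\qquad
\tau(W_i)=0,\qquad
\norm{W_i}_2^2\leq3.
\end{equation}
The proof has four steps.

\medskip
\noindent\emph{Step 1: The hidden arc.}
Let $Q=W^*(W_1,\ldots,W_n)\subset M_1$. By~\eqref{split}, we have $N\subset Q\vee M_2$. Since $V_i^{\hid}\in M_1$, Lemma~\ref{freeexp} gives
\[
\norm{E_NV_i^{\hid}}_2\leq\norm{E_QV_i^{\hid}}_2.
\]
We apply Corollary~\ref{cumulant} to the $n$-tuple $W$. By Proposition~\ref{poisson},
\[
\kappa_{k+1}\bigl(V_i^{\hid},Y_{w_1}^{\hid},\ldots,Y_{w_k}^{\hid}\bigr)
=\Bigl(\int_\varepsilon^1\sigma'\sigma^k\Bigr)\tau(u_iu_{w_1}\cdots u_{w_k}).
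\]
The integral equals $((\rho/2)^{k+1}-\rho^{k+1})/(k+1)$, and the cumulant vanishes for $k=0$. Using $t\geq1$, \eqref{kesten} and $2\sqrt n\rho^2=1$, we find
\[
\sum_{i=1}^n\norm{E_NV_i^{\hid}}_2^2
\leq\sum_{k\geq1}\frac{(2\sqrt n\rho^2)^{k+1}}{(k+1)^2}\leq1.
\]
The Cauchy--Schwarz inequality and~\eqref{sizes} now give
\begin{equation}\label{hidden}
\Bigl|\sum_{i=1}^n\ip{V_i^{\hid}}{E_NY_i}_2\Bigr|
=\Bigl|\sum_{i=1}^n\ip{E_NV_i^{\hid}}{Y_i}_2\Bigr|
\leq\sqrt{n\rho^2}.
\end{equation}

\medskip
\noindent\emph{Step 2: Locating the visible arc.}
Set
\[
B=\pi(b),\qquad
H=\frac{X_0-2\sqrt t}{L}=B+\frac{\sqrt t}{L}(S_0-2),
\]
and let $f\in N\cap M_2$ be the positive part of $H$. Let $q$ be the support projection of $f$. We claim that
\begin{equation}\label{f}
\tau(q)\leq\varepsilon,\qquad
\norm f_2^2\leq\norm B_2^2\leq2\varepsilon,\qquad
\norm{f-B}_2^2\leq\frac{3\varepsilon}{L}.
\end{equation}
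Observe first that $H\leq B$, because $S_0\leq2$. Let $e$ be the projection onto the kernel of $B=spbs$, so that $\tau(1-e)\leq\tau(p)=\varepsilon$. The quadratic form of $H$ is non-positive on the range of $e$, and it is strictly positive on the non-zero vectors in the range of $q$. Hence $q\wedge e=0$, and $\tau(q)\leq\tau(1-e)\leq\varepsilon$.

By~\eqref{pi}, we have $\tau(B)\leq\varepsilon$ and $\tau(B^2)\leq\varepsilon+\varepsilon^2\leq2\varepsilon$. Since $f\geq0$ and $H\leq B$,
\[
\tau(f^2)=\tau(fH)\leq\tau(fB),
\]
and in particular $\norm f_2\leq\norm B_2$. Since $f\geq H$, $B\geq0$ and $\tau(S_0B)=0$, we also have
\[
\tau(fB)\geq\tau(HB)=\tau(B^2)-\frac{2\sqrt t}{L}\tau(B).
\]
These two inequalities imply
\[
\norm{f-B}_2^2\leq\tau(B^2)-\tau(fB)\leq\frac{2\sqrt t}{L}\tau(B)\leq\frac{3\varepsilon}L,
\]
and the claim is proved.

\medskip
\noindent\emph{Step 3: Recovering the velocity on the visible arc.}
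Fix $1\leq i\leq n$ and put $y=p\sigma u_i$. As $p\sigma'=\gamma b^2\sigma$, we have $V_i^{\vis}=\gamma\pi(byb)$. We approximate this element by $\gamma fX_if\in N$. Write
\begin{equation}\label{three}
fX_if-\pi(byb)
=fW_if+\bigl(fY_i^{\vis}f-BY_i^{\vis}B\bigr)+\bigl(BY_i^{\vis}B-\pi(byb)\bigr).
\end{equation}
For the first term, recall that $W_i$ is centered and free from $f$. Thus
\[
\norm{fW_if}_2^2=\tau(f^2W_if^2W_i)=\tau(f^2)^2\tau(W_i^2)\leq12\varepsilon^2,
\]
and consequently
\[
\norm{fW_if}_1\leq\norm q_2\norm{fW_if}_2\leq4\varepsilon^{3/2}.
\]
For the second term, H\"older's inequality, \eqref{sizes} and~\eqref{f} give
\[
\norm{fY_i^{\vis}f-BY_i^{\vis}B}_1
\leq4\rho\,\norm{f-B}_2\bigl(\norm f_2+\norm B_2\bigr)
\leq\frac{20\rho\varepsilon}{\sqrt L}.
\]
For the third term, let $T=ps^2p$. By~\eqref{pi}, we have $\tau(T)=\varepsilon$ and $\tau(T^2)=\tau(\pi(p)^2)=\varepsilon+\varepsilon^2$. It follows that $\norm{T-p}_2=\varepsilon$. Since $b$ and $y$ belong to $p\cA$,
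\[
BY_i^{\vis}B-\pi(byb)=sb\,(TyT-y)\,bs
=sb\,\bigl((T-p)yT+y(T-p)\bigr)\,bs.
\]
The $L^1$-norm of this element is at most $4\varepsilon\rho(\sqrt{2\varepsilon}+\sqrt\varepsilon)\leq10\varepsilon^{3/2}$.

Inserting the three bounds into~\eqref{three}, and using~\eqref{constants} and~\eqref{gamma}, we obtain
\begin{equation}\label{recover}
\norm{V_i^{\vis}-\gamma fX_if}_1
\leq2\Bigl(\frac{20\rho}{\sqrt L}+14\sqrt\varepsilon\Bigr)
\leq\frac\rho{100}.
\end{equation}

\medskip
\noindent\emph{Step 4: Adding the contributions.}
For $1\leq i\leq n$, formula~\eqref{pi} gives
\[
\ip{V_i^{\vis}}{Y_i}_2=\int_0^\varepsilon\sigma'\sigma=\frac38\rho^2.
\]
The element $Y_i-E_NY_i$ is orthogonal to $fX_if$ and has operator norm at most $8\rho$. Hence~\eqref{recover} implies
\begin{equation}\label{visible}
\ip{V_i^{\vis}}{E_NY_i}_2\geq\frac38\rho^2-\frac{8\rho^2}{100}\geq\frac{\rho^2}4.
\end{equation}
There remains the index $0$. As $\pi$ is positive and preserves the trace, splitting $b'$ into its positive and negative parts gives $\norm{V_0}_1\leq L\int\abs{b'}=2L$. Since $\norm{Y_0}\leq4L$,
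\begin{equation}\label{mark}
\abs{\ip{V_0}{E_NY_0}_2}\leq8L^2.
\end{equation}
From~\eqref{hidden}, \eqref{visible} and~\eqref{mark}, we conclude that
\[
\sum_{i=0}^n\ip{V_i}{E_NY_i}_2
\geq\frac{n\rho^2}4-\sqrt{n\rho^2}-8L^2
=\frac{10^{18}}4-10^9-8\cdot10^{16}>0.
\]
This is~\eqref{goal}.
\end{proof}

\begin{remark}[The role of freeness]
The mark costs the fixed amount~\eqref{mark}, so the argument requires $n\rho^2$ to be large. Step~1 allows this only because the norm of $\sum_iu_i$ is much smaller than $n$. If $G$ were replaced by an amenable group, for instance $(\mathbb Z/2\mathbb Z)^n$, this norm would equal $n$. The series of cumulants would then diverge as soon as $n\rho^2>t$.
\end{remark}

\subsection{Reduction to two variables}

We now place the variables $X_i$ on the diagonal of a single matrix. A second variable, together with large off-diagonal entries, will give access to the matrix units.

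\begin{theorem}[Failure of the cyclic-gradient conjecture]\label{main}
Let $m\geq2$. There exist an $R^\omega$--embeddable tracial von Neumann algebra $\mathcal Z$, a periodic group $(\beta_r)_{r\in\R}$ of trace-preserving automorphisms of $\mathcal Z$, and a self-adjoint tuple $Z\in\mathcal Z^m$ with the following properties.
\begin{enumerate}
\item The curve $r\mapsto\beta_r(Z)$ is smooth in operator norm. We denote its velocity at $r=0$ by $U$.
\item Let $\widetilde S$ be a standard semicircular $m$-tuple free from $\mathcal Z$, and let $\zeta^t$ be the conjugate variables of $Z+\sqrt t\widetilde S$. Then $\ip{U}{\zeta^t}_2<0$ for all $t$ in a Borel subset of $[1,2]$ which has positive measure and contains $1$.
\end{enumerate}
In particular, $Z+\widetilde S$ generates an $R^\omega$--embeddable algebra, its conjugate variables have operator norm at most $2$, and they do not belong to $\cG(Z+\widetilde S)$.
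\end{theorem}

\begin{proof}
We start with $m=2$. Keep the notation of Theorem~\ref{many}, set $d=n+1$, and let $(e_{ij})_{0\leq i,j\leq n}$ be the matrix units. We take $\mathcal Z=M_d(\cY)$ and $\beta_r=\id\otimes\alpha_r$. For a positive integer $K$, to be chosen later, put
\[
Z_1=K^2\sum_{j=0}^nj\,e_{jj},
\qquad
Z_2=\frac1{\sqrt d}\Bigl(\sum_{i=0}^nY_ie_{ii}+K\sum_{i\neq j}e_{ij}\Bigr).
\]
Property (1) holds, with
\[
U_1=0,\qquad U_2=\frac1{\sqrt d}\sum_{i=0}^nV_ie_{ii}.
\]
Let $\Sigma$ be as in Proposition~\ref{matrix}, with $c_{ii}=S_i$. Let $\Sigma'$ be a standard semicircular variable free from the algebra of matrices over $\cY$ and all the $c_{ij}$. We may then take $\widetilde S=(\Sigma',\Sigma)$.

Fix $t\in[1,2]$, and write $\widetilde X=Z+\sqrt t\widetilde S$ and $N_K=W^*(\widetilde X)$. Recall that $X=Y+\sqrt tS$ and $N=W^*(X)$. We have
\[
\sqrt d\,\widetilde X_2=\sum_iX_ie_{ii}+\sum_{i\neq j}(K+\sqrt t\,c_{ij})e_{ij}.
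\]
Thus $N_K$ is contained in the algebra
\[
\widehat N=M_d\bigl(N\vee W^*(c_{ij}:i<j)\bigr)\vee W^*(\Sigma'),
\]
which does not depend on $K$. Two applications of Lemma~\ref{freeexp} give
\[
\widehat U:=E_{\widehat N}U_2=\frac1{\sqrt d}\sum_i(E_NV_i)e_{ii}\in M_d(N).
\]
In particular, $E_{N_K}U_2=E_{N_K}\widehat U$.

We claim that $E_{N_K}\widehat U\to\widehat U$ in $L^2$ as $K\to\infty$. Let $q_j\in N_K$ be the spectral projection of $K^{-2}\widetilde X_1$ for the interval $(j-\frac12,j+\frac12)$. This operator differs from $\sum_jje_{jj}$ by $O(K^{-2})$ in norm, so the Riesz formula gives $\norm{q_j-e_{jj}}=O(K^{-2})$. As $\norm{\widetilde X_2}=O(K)$, we deduce the norm convergences
\[
\sqrt d\,q_i\widetilde X_2q_i\longrightarrow X_ie_{ii},
\qquad
\frac{\sqrt d}K\,q_i\widetilde X_2q_j\longrightarrow e_{ij}\quad(i\neq j).
\]
Taking sums and products, we see that the distance to $N_K$ of every matrix of polynomials in $X$ tends to zero. These matrices are dense in $L^2(M_d(N))$, and the claim follows.

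By~\eqref{xi} and the claim, as $K\to\infty$,
\[
\ip{U}{\zeta^t}_2=\frac{\ip{E_{N_K}U_2}{\Sigma}_2}{\sqrt t}
\longrightarrow\frac{\ip{\widehat U}{\Sigma}_2}{\sqrt t}
=\frac1{d^2\sqrt t}\sum_i\ip{E_NV_i}{S_i}_2
=\frac{\ip{V}{\xi}_2}{d^2}.
\]
The limit is negative by Theorem~\ref{many}. Hence each $t\in[1,2]$ belongs, for all large $K$, to the set
\[
F_K=\{t\in[1,2]:\ip{U}{\zeta^t}_2<0\}.
\]
This set is Borel. Indeed, for fixed $a$ and $K$, the quantity
\begin{equation}\label{lsc}
\norm{E_{N_K}a}_2^2=\sup_{P\in\mathscr P}
\bigl(2\operatorname{Re}\ip{a}{P(\widetilde X)}_2-\norm{P(\widetilde X)}_2^2\bigr)
\end{equation}
is lower semicontinuous in $t$, and we may polarize. By dominated convergence, the measure of $F_K$ tends to $1$. Any sufficiently large $K$ therefore gives (2).

For $m>2$, we append $Z_3=\cdots=Z_m=0$. The new velocities vanish, and the first two conjugate variables are unchanged by Lemma~\ref{freeexp}.

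Finally, $G$ is residually finite, so $L(G)$ is $R^\omega$--embeddable. This property passes to subalgebras, tensor products and free products (see~\cite{Vasym} for the last). It therefore holds for $\mathcal Z$ and for $W^*(Z+\widetilde S)$. The remaining assertions follow from~\eqref{xi} and Lemma~\ref{criterion}.
\end{proof}

Every polynomial in one variable is a derivative. Conjecture~\ref{conj} thus holds for all $m$-tuples if and only if $m=1$.

\section{Some consequences for free entropy}

In this section, we fix $m\geq2$ and denote by $X=Z+\widetilde S$ the tuple of Theorem~\ref{main}, with conjugate variables $\xi$.

\subsection{The entropy defined through cyclic gradients}

Let $A$ be a bounded self-adjoint $m$-tuple. If $A$ has conjugate variables, let $\Phi^{\cyc}(A)$ be the squared norm of their orthogonal projection onto $\cG(A)$. Recall from~\cite{Voic} that
\[
\chi^*(A)=\frac12\int_0^\infty\Bigl(\frac m{1+h}-\Phi^*(A+\sqrt hS')\Bigr)dh+\frac m2\log(2\pi e),
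\]
where $S'$ is a standard semicircular family free from $A$. We define $\chi^{\cyc}(A)$ by the same formula, with $\Phi^{\cyc}$ in place of $\Phi^*$.

\begin{corollary}
We have $\Phi^{\cyc}(X)<\Phi^*(X)\leq m$ and
\[
-\infty<\chi^*(X)<\chi^{\cyc}(X)<+\infty.
\]
\end{corollary}

\begin{proof}
The tuple $X_h=X+\sqrt hS'$ has the law of $Z+\sqrt{1+h}\,\widetilde S$. It is itself a cyclic gradient, and its inner product with its conjugate variables is $m$. Together with~\eqref{xi}, this gives
\[
\frac{m^2}{\norm X_2^2+mh}\leq\Phi^{\cyc}(X_h)\leq\Phi^*(X_h)\leq\frac m{1+h}.
\]
Both Fisher informations are lower semicontinuous in $h$, as in~\eqref{lsc}. The two outer bounds differ by $O(h^{-2})$ at infinity, so both entropies are finite. By Theorem~\ref{main} and Lemma~\ref{criterion}, the middle inequality is strict at $h=0$ and on a set of positive measure.
\end{proof}

\subsection{The chain rule and stationarity}

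The classical entropy of $A(r)+\Gamma$, with $\Gamma$ an independent Gaussian vector, can be differentiated along any smooth bounded curve $A(r)$ by pairing the velocity with the score. No notion of free entropy can satisfy the corresponding rule.

\begin{corollary}
There is no real-valued function $F$ on the laws of semicircular perturbations such that
\[
\frac d{dr}\Big|_{r=0}F\bigl(A(r)+S'\bigr)=\ip{A'(0)}{\xi_{A(0)+S'}}_2
\]
for every norm-smooth curve $A(r)$ of self-adjoint $m$-tuples in an $R^\omega$--embeddable algebra free from $S'$. Here $\xi_{A(0)+S'}$ denotes the conjugate variables of $A(0)+S'$.
\end{corollary}

\begin{proof}
For $A(r)=\beta_r(Z)$, the law of $A(r)+S'$ is constant, while the right-hand side is negative.
\end{proof}

Bogachev and R\"ockner~\cite{BR} proved that, if a probability measure on $\R^m$ solves the stationary Fokker--Planck equation with a square-integrable drift $-\eta$, then its score is the projection of $\eta$ onto the closure of the gradients. When $\eta$ already lies in this closure, it is equal to the score. The free analogue fails.

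\begin{corollary}
There is a self-adjoint $\eta\in\cG(X)$ which satisfies the stationary free Fokker--Planck equation
\[
\sum_i\tau\bigl(\eta_i\mathscr D_iP(X)\bigr)
=\sum_i(\tau\otimes\tau)\bigl(\partial_i\mathscr D_iP(X)\bigr),
\qquad P\in\mathscr P,
\]
but not the Schwinger--Dyson equation~\eqref{SD}.
\end{corollary}

\begin{proof}
Let $\eta$ be the projection of $\xi$ onto $\cG(X)$. It is self-adjoint, since $\cG(X)$ is stable under the involution, and it has the same pairing as $\xi$ with every cyclic gradient. On the other hand, $\eta\neq\xi$, and~\eqref{SD} has at most one solution.
\end{proof}

\subsection{Further questions}

Our estimates give no control of the Jacobian $\mathscr J\xi=(\bar\partial_j\xi_i)_{i,j}$ of the conjugate variables. The following restricted forms of the conjecture therefore remain.

\begin{question}
Does $\xi$ belong to $\cG(X)$ when $X$ has Lipschitz conjugate variables? Does it at least under the positive curvature condition of~\cite{Diez}?
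\end{question}

The proof also relies on the non-amenability of $G$, through~\eqref{kesten}.

\begin{question}
Does Conjecture~\ref{conj} hold for $Y+\sqrt tS$ whenever $W^*(Y)$ is amenable?
\end{question}

\end{document}
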